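\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dcf}{\operatorname{DCF}}

\title{Finite-dimensional permutation groups in stable theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

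\begin{document}

\begin{abstract}
It is shown that, in every stable theory, the degree of generic transitivity of a strongly connected permutation group is bounded by an explicit function of the dimension of the set it acts on. Dimension can mean finite Lascar rank, the leading coefficient of an infinite Lascar rank, or weight with respect to a regular type. Bounds on the rank and base size of definably primitive superstable groups follow. For finite Morley rank such bounds are due to Borovik and Cherlin, whose proof rests on the classification theory of simple groups. The proof given here uses no classification and no torsion. Applying it to binding groups, it is deduced that if a type $p$ of weight $n$ in a superstable theory is nonorthogonal to a definable set, then a Morley power of $p$ depending only on $n$ is not weakly orthogonal to that set. The bound in Hrushovski's theorem on almost orthogonal regular types is extended to semiregular types of every weight.
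\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Two definable sets can be related in a way that no single element detects. Three solutions of a Riccati equation may be independent from the constants, although any four have constant cross-ratio. The relation is hidden by a multiply transitive group of automorphisms, in this case $\mathrm{PGL}_2$ acting on the projective line. In general, the number of elements needed to witness a relation is governed by how transitive a definable group can be.

Freitag, Jimenez and Moosa~\cite{FJM} bound this number for finite rank types in differentially closed fields, where the primitive groups involved are algebraic. In this article we bound it in every superstable theory and at every rank. No description of the groups is available in that generality, and we do not use one.

By a {\em permutation group} $(G,S)$ we mean a faithful transitive action in which $G$ and $S$ are type-definable and the operations are relatively definable. If $G$ is connected then $S$ has a unique generic type $p$. The action is {\em generically $k$-transitive} if all realisations of the Morley power $p^{(k)}$ lie in one orbit. Throughout,
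\[
N(n):=(n+1)^{cn},
\]
where $c$ is an absolute, effectively computable, positive integer. Our results are as follows.

\smallskip
\subsection{Generic transitivity}
Hrushovski~\cite{H89} proved that a stable group acting on a regular type is at most generically $3$-transitive. Borovik and Cherlin~\cite{BC} proved that, for groups of finite Morley rank, generic transitivity is bounded in terms of the rank of $S$. Their argument uses the theory of $2$-torsion in such groups, including the classification of the simple groups of even and mixed type~\cite{ABC}. That theory is unavailable even for finite Lascar rank, where torsion need not lift from a quotient.

The sharp bound conjectured in~\cite{BC}, namely $n+2$ in rank $n$, was established for $n=2$ in~\cite{AW}, for algebraic groups in~\cite{FM,KR2}, and for finite rank differential-algebraic groups in~\cite{FJM}. Karhum\"aki and Ramsey~\cite{KR1} obtained an analogue of the Borovik-Cherlin theorem for pseudofinite groups of finite $SU$-rank. To our knowledge, no bound was known for general superstable groups beyond the regular case.

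\begin{customthm}{A}\label{A}
Suppose $(G,S)$ is a connected permutation group in a superstable theory, with $S$ infinite. Let $n$ be the largest coefficient in the Cantor normal form of $U(S)$. If the action is generically $k$-transitive then $k<N(n)$.
\end{customthm}

This follows from our main result, Theorem~\ref{main} below, which holds in any stable theory with an additive notion of dimension. For finite Morley rank it gives an elementary proof of the theorem of Borovik and Cherlin.

\smallskip
\subsection{Primitive groups and bases}
A permutation group is {\em definably primitive} if its point stabilisers are maximal among proper relatively definable subgroups. A {\em base} is a set of points that only the identity fixes.

\begin{customthm}{B}\label{B}
Suppose $(G,S)$ is a definably primitive permutation group in a superstable theory, with $S$ infinite. Then $U(S)=\omega^\alpha\cdot n$ for some $\alpha$ and $n$, we have $U(G)<\omega^\alpha\cdot N(n)$, and any $N(n)$ independent generic points of $S$ form a base.
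\end{customthm}

This is proved as Corollary~\ref{prim}. The group need not be connected.

\smallskip
\subsection{Nonorthogonality}
The main theorem of~\cite{H89} implies that, for nonorthogonal regular types $p$ and $q$ over a common set in a stable theory, $p^{(4)}$ is not weakly orthogonal to $q^{(\omega)}$. Hrushovski proposed two generalisations in~\cite[Section~2]{H89}; see also the discussion in~\cite[Section~5]{FJM}. One is to allow $p$ to be non-regular, and the other is to bound the power of $q$ as well. Both are achieved in~\cite{FJM} for finite rank types in $\dcf_0$. We obtain the first in general.

\begin{customthm}{C}\label{C}
In a superstable theory, suppose $p\in S(A)$ is stationary of weight $n$ and $X$ is type-definable over $A$. If $p$ is nonorthogonal to $X$ then $p^{(N(n))}$ is not weakly orthogonal to $X$.
\end{customthm}

Every type in a superstable theory has finite weight, at most the sum of the coefficients of its $U$-rank. So the theorem applies to all stationary types. Without superstability we have:

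\begin{customthm}{D}\label{D}
In a stable theory, suppose $q\in S(A)$ is regular and $p\in S(A)$ is $q$-semiregular of weight $n\geq1$. Then $p^{(N(n))}$ is not weakly orthogonal to $q^{(\omega)}$.
\end{customthm}

These are proved in Section~\ref{nonorth}. In Section~\ref{limits} we show that semiregularity cannot be dropped from Theorem~\ref{D}, and that the second generalisation fails for $\omega$-stable theories.

\smallskip
\subsection{The method}
The proof has two parts. By induction on dimension, a group with a very high degree of generic transitivity is highly transitive outright, apart from zero-dimensional exceptions. A generic element $g$ of such a group has cycles of every small length, and it is also generic in a subgroup of controlled dimension $d$. On the other hand, $g^\ell$ is again generic for all but $d$ primes $\ell$. For such a prime, an $\ell$-cycle of $g$ would make the fixed sets of $g,g^\ell,g^{\ell^2},\dots$ increase strictly, which stability forbids.

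The resulting bound is far larger than $n+2$. We prove neither the sharp bound of~\cite{BC} nor the linear bound on base size proposed in~\cite{BD}. What is new is that a bound exists in this generality.

\bigskip
\section{Dimension}

\noindent
We work in a saturated model of a stable theory $T=T^{\mathrm{eq}}$, and name parameters freely. Groups, subgroups, and the sets they act on are type-definable. Operations and actions are relatively definable. We use the following standard results, for which see~\cite{H90,GST,Wagner}.

\begin{fact}\label{stablefacts}
Let $G$ be a group.
\begin{enumerate}
\item Every subgroup is an intersection of relatively definable subgroups.
\item An intersection of uniformly relatively definable subgroups equals a finite subintersection.
\item The stabiliser of a global type under an action of $G$ is type-definable. In particular, so is the normaliser of a connected subgroup.
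\item If $G$ is connected and defined over $B$, and a generic of $G$ forks with $e$ over $B$, then $G$ has a relatively definable normal subgroup $K$ of infinite index such that $G/K$ is internal to $\tp(e/B)$.
\end{enumerate}
\end{fact}

\begin{definition}
A {\em dimension} assigns a value $\dim(a/B)\in\mathbb N\cup\{\infty\}$ to each finite set $a$ and small set $B$. It is invariant under the automorphisms fixing some small set, which we name. Whenever $\dim(a/B)$ and $\dim(b/B)$ are finite, we require:
\begin{itemize}
\item[(D1)] $\dim(ab/B)=\dim(a/Bb)+\dim(b/B)$.
\item[(D2)] If $C\supseteq B$ then $\dim(a/C)\leq\dim(a/B)$, with equality if $a$ is independent from $C$ over $B$.
\item[(D3)] If $e\in\acl(Ba)$ then $\dim(e/B)<\infty$ and $\dim(e/Ba)=0$.
\item[(D4)] If $C\supseteq B$ then $\dim(a/C)=\dim(a/BC_0)$ for some finite $C_0\subseteq C$.
\end{itemize}
\end{definition}

\begin{example}\label{dims}
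We need two dimensions.
\begin{enumerate}
\item Fix an ordinal $\alpha$. Put $\dim(a/B)=m$ if $U(a/B)=\omega^\alpha\cdot m+\varepsilon$ with $\varepsilon<\omega^\alpha$, and $\dim(a/B)=\infty$ if there is no such $m$. Here (D1) follows from the Lascar inequalities.
\item Fix a regular type $r$. Let $\dim(a/B)$ be the $r$-weight of $\stp(a/B)$ if this type is $r$-simple, and $\infty$ otherwise. See~\cite[\S7.1]{GST} for (D1)--(D3). After an independent extension of the base, $a$ has the same $r$-closure as a finite independent tuple of realisations of $r$. So (D4) follows from the finite character of forking.
\end{enumerate}
\end{example}

Fix a dimension. For a set $Y$ type-definable over $B$, let $\dim Y$ be the supremum of $\dim(y/B)$ for $y\in Y$. As with $U$-rank, (D1)--(D3) show that the generics of a finite-dimensional group $G$ have dimension $\dim G$, and that
\[
\dim G=\dim G_z+\dim Gz
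\]
for any point $z$ of a $G$-set. We write $\codim H=\dim G-\dim H$ for $H\leq G$.

If $G$ acts faithfully on a finite-dimensional set then, by Fact~\ref{stablefacts}(2), it has a finite base $\bar b$. As $g\in\dcl(\bar b,g\bar b)$, the group is finite-dimensional once $\bar b$ is named. So we assume from now on that all groups are finite-dimensional.

The next lemma treats together the $\alpha$-connected components of~\cite{BL} and Hrushovski's $r$-connected components.

\begin{lemma}\label{flat}
Let $G$ be a group.
\begin{enumerate}
\item An intersection of a small family of relatively definable subgroups has the same dimension as some finite subintersection.
\item There is a smallest subgroup $G^\flat$ of codimension zero. It is normal, connected, and defined over the same parameters as $G$.
\item If $G=G^\flat$ is defined over $B$, and $g\in G$ has $\dim(g/B)=\dim G$, then $g$ is generic over $B$.
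\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $H=\bigcap H_i$, with the family closed under finite intersections, and let $g$ be generic over the parameters. The dimension of $g$ over $gH_i$ is $\dim H_i$. Its dimension over all these cosets is at most $\dim H$. Apply (D4).

(2) Intersect all relatively definable subgroups of codimension zero. By Fact~\ref{stablefacts}(2) this is the intersection of a small family, so it has codimension zero by~(1). By Fact~\ref{stablefacts}(1) it lies in every subgroup of codimension zero. The other assertions follow.

(3) We may assume $B$ is a model. Let $m=\dim G$, take $h$ generic over $Bg$, and put $x=gh$. Then $x$ is generic over $B$ and $\dim(h/Bx)=m$. It suffices to show that $x$ and $h$ are independent over $B$, since then $g=xh^{-1}$ is generic.

Suppose not. The canonical base of $\stp(h/Bx)$ then contains some $e\in\acl(Bx)$ outside $\acl(B)$. This $e$ is definable over a finite Morley sequence $\bar h=(h_1,\dots,h_s)$ in that type. As $\dim(\bar h/Bx)=sm=\dim(\bar h/B)$, additivity gives $\dim(x/B\bar h)=m$. Hence $\dim(x/Be)=m$, and so $\dim(e/B)=0$. By Fact~\ref{stablefacts}(4), $G$ has a proper subgroup of codimension zero, a contradiction.
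\end{proof}

Borrowing the terminology of~\cite{CS}, we call $G$ {\em strongly connected} if $G=G^\flat$. The group $G^\flat$ is always strongly connected, and contains every strongly connected subgroup of $G$. We will often use two properties of a strongly connected group $G$:
\begin{itemize}
\item A zero-dimensional orbit of $G$ is a single point.
\item If $S$ is an orbit of dimension $n$, then the tuples in $S^k$ of dimension $kn$ over a set of definition $B$ are exactly the tuples of independent generics over $B$.
\end{itemize}
For the second, it is enough to treat $k=1$. Suppose $\dim(y/B)=n$, and take $z\in S$ independent from $y$ over $B$. Choose $g$ with $gz=y$ and $\dim(g/Bzy)=\dim G_z$. Then $\dim(g/Bz)=\dim G$, so $g$ is generic over $Bz$, and hence so is $y$.

\bigskip
\section{Primitive actions}

\noindent
By an {\em $n$-dimensional action} we mean an action of a group $G$ on a set $S$ of dimension $n>0$ such that $G^\flat$ is transitive and the kernel has dimension zero. The set $S$ then has a unique generic type, which is $G$-invariant.

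\begin{lemma}\label{faithful}
In an $n$-dimensional action, the normal subgroup
\[
K=\{g\in G: gz=z\text{ for $z$ generic over }g\}
\]
has dimension zero. A strongly connected subgroup that fixes a point generic over its parameters is trivial.
\end{lemma}

\begin{proof}
The subgroup $K$ is relatively definable because the generic type is definable. If $g$ and $z$ are independent generics of $K^\flat$ and $S$, then $gz=z$. So $K^\flat$ fixes $z$. Being normal, it lies in the kernel, and is therefore trivial. Finally, a subgroup as in the second assertion has its generics in $K$, so is contained in $K$.
\end{proof}

Let $z_1,z_2,\dots$ be independent generics of $S$, and put
\[
G_j:=(G_{z_1,\dots,z_j})^\flat,\qquad o_j:=\dim(G_jz_{j+1})=\dim G_j-\dim G_{j+1}.
\]
The sequence $n=o_0,o_1,\dots$ is nonincreasing, and $o_j=0$ only if $G_j=1$. A tuple in $S^j$ is {\em free} if its orbit has dimension $jn$. The {\em degree}, $\deg G$, is the largest $k$ for which there is a free $k$-tuple. For $j\leq\deg G$ the free $j$-tuples form a single orbit, which contains all tuples of independent generics. Thus $\deg G$ is the degree of generic transitivity.

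We define $\deg H$ in the same way for a strongly connected subgroup $H$, still with respect to $S$. If $\deg H\geq1$ then $H$ has exactly one orbit of dimension $n$, and it contains all points generic over the parameters of $H$. By Lemma~\ref{faithful}, the action of $H$ on this orbit is an $n$-dimensional action of the same degree. We apply all definitions and results to $H$ through this action. Note that $\deg G_j=\deg G-j$ for $j\leq\deg G$.

Call an $n$-dimensional action {\em primitive} if no subgroup $H$ containing a point stabiliser satisfies $0<\codim H<n$. For finite Morley rank the following is due to Borovik and Cherlin~\cite{BC}.

\begin{lemma}\label{tail}
In a primitive action, $0<o_j<n$ implies $o_{j+1}<o_j$. Hence, if $k=\deg G$, then $\dim G_k\leq\binom n2$ and $G_{k+n-1}=1$.
\end{lemma}

\begin{proof}
Suppose $0<o_j=o_{j+1}<n$. For a $(j+1)$-tuple $(\bar a,y)$ of independent generics, let $q(\bar a,y)$ be the global generic type of the orbit $(G_{\bar a})^\flat y$. If $b$ is a further independent generic, then $(G_{\bar ab})^\flat y$ is a subset of this orbit of the same dimension. So it has the same generic type. By symmetry, $q(\bar a,y)$ is unchanged when an entry of $\bar a$ is replaced by $b$. Replacing the entries one at a time, we see that $q:=q(\bar a,y)$ depends only on $y$.

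Let $H$ be the stabiliser of $q$. Given $g\in G_y$, choose $\bar a$ generic over $g$ and $y$. Then $gq=q(g\bar a,y)=q$, so $G_y\leq H$. Also $(G_{\bar a})^\flat\leq H$, so $\dim Hy\geq o_j>0$ and $\codim H<n$. By primitivity $H\supseteq G^\flat$. But a $G^\flat$-invariant type is the generic type of $S$, whereas $q$ has dimension $o_j<n$.
\end{proof}

\begin{lemma}\label{normal}
Suppose $G$ is strongly connected and primitive on $S$, with $\dim S=n$.
\begin{enumerate}
\item Every nontrivial strongly connected normal subgroup is transitive.
\item If finitely many normal subgroups, each of codimension at most $R$, have a zero-dimensional intersection, then $\dim G\leq R+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a subgroup $M$ fixes no point, as otherwise it would lie in the kernel. So $\dim Mz>0$, that is, $\codim MG_z<n$. Hence $MG_z=G$.

(2) Take a minimal such family $K_1,\dots,K_s$. Put $K=K_s^\flat$ and $M=(K_1\cap\dots\cap K_{s-1})^\flat$, where $M=G$ if $s=1$. Then $M$ is nontrivial, hence transitive. The $K$-conjugacy class of $m\in M$ lies in the zero-dimensional set $m(M\cap K)$, so $K$ centralises $M$. Therefore $K_z$ acts trivially on $S$, and $\dim K\leq n$.
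\end{proof}

\bigskip
\section{The cycles of a generic element}

\noindent
In this section $(G,S)$ is an $n$-dimensional action with $G$ strongly connected. For $j\geq 0$, consider the following substitute for outright $(j+1)$-transitivity:
\begin{itemize}
\item[$(T_j)$] For every free $j$-tuple $\bar a$ and every $y\in S$, either $(\bar a,y)$ is free or $\dim(y/\bar a)=0$.
\end{itemize}
Condition $(T_0)$ always holds. To check $(T_j)$ it suffices to take $\bar a=(z_1,\dots,z_j)$. Indeed, if $g$ is generic over $\bar ay$ then $g\bar a$ is a tuple of independent generics, and $\dim(y/\bar a)\leq\dim(gy/g\bar a)$.

\begin{proposition}\label{cycles}
Suppose $J\leq\deg G$ and $(T_j)$ holds for all $j\leq J$. Then the number of primes $\ell\leq J/2$ is at most $\dim G_J$.
\end{proposition}

\begin{proof}
We use the following estimate twice. If $\bar a$ is a free tuple and $w\in G$ satisfies $\dim(w\bar a/\bar a)=0$, where $w\bar a$ is the image of $\bar a$ under $w$, then
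\begin{equation}\label{count}
\dim(w,\bar a)\leq\dim(\bar a)+\dim G_{\bar a}\leq\dim G.
\end{equation}

\smallskip
\noindent{\em Step 1: A generic element of $G$ has a cycle of length $\ell$, for every $\ell\leq J/2$.}

Let $\bar z=(z_1,\dots,z_\ell)$. The elements sending $\bar z$ to $(z_2,\dots,z_\ell,z_1)$ form a coset of $G_{\bar z}$. Let $w$ be generic in this coset over $\bar z$, so that $\dim(w,\bar z)=\dim G$. By Lemma~\ref{flat}(3), it suffices to show that $e:=\dim(\bar z/w)$ is zero.

Suppose $e>0$. Let $\bar y=(y_1,\dots,y_\ell)$ realise a nonforking extension of $\tp(\bar z/w)$ to $w,\bar z$. Then $\bar y$ is also a cycle of $w$, and $\dim(w,\bar z,\bar y)=\dim G+e$. As $\bar y\in\dcl(w,y_1)$, we have $\dim(y_1/\bar z)\geq e$. So $(\bar z,y_1)$ is free, by $(T_\ell)$.

Let $i\leq\ell$ be maximal such that $\bar a=(\bar z,y_1,\dots,y_i)$ is free. If $i=\ell$ then $w$ permutes the entries of $\bar a$. If $i<\ell$ then the only other point occurring in $w\bar a$ is $y_{i+1}$, and $\dim(y_{i+1}/\bar a)=0$ by $(T_{\ell+i})$. In both cases \eqref{count} applies. This is a contradiction, since $(w,\bar a)$ is interdefinable with $(w,\bar z,\bar y)$.

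\smallskip
From now on let $\bar z=(z_1,\dots,z_J)$, let $d=\dim G_J$, and let $v$ be generic in $G_J$ over $\bar z$.

\smallskip
\noindent{\em Step 2: The element $v$ is generic in $G$.}

We have $\dim(v,\bar z)=\dim G$, so we must show that $\dim(z_i/v)=0$ for each $i$. Otherwise, let $y$ realise a nonforking extension of $\tp(z_i/v)$ to $v,\bar z$. Then $\dim(v,\bar z,y)>\dim G$. But $(\bar z,y)$ is free by $(T_J)$, and $v$ fixes it. This contradicts~\eqref{count}.

\smallskip
\noindent{\em Step 3: For all but at most $d$ primes $\ell$ we have $\tp(v^\ell)=\tp(v)$.}

Work over $\bar z$, and put $\lambda(m)=\dim(v/v^m)\leq d$. Suppose $m$ and $m'$ are coprime, and let $u=v^{mm'}$. Since $v\in\dcl(v^m,v^{m'})$,
\begin{align*}
\lambda(mm')=\dim(v/u)&\leq\dim(v^m/u)+\dim(v^{m'}/u)\\
&=\bigl(\lambda(mm')-\lambda(m)\bigr)+\bigl(\lambda(mm')-\lambda(m')\bigr).
\end{align*}
Thus $\lambda(mm')\geq\lambda(m)+\lambda(m')$. So at most $d$ primes have $\lambda(\ell)>0$. For any other prime, $v^\ell$ is an element of $G_J$ of dimension $d$, and hence realises the generic type of $G_J$.

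\smallskip
\noindent{\em Step 4: No prime $\ell\leq J/2$ has $\tp(v^\ell)=\tp(v)$.}

Otherwise all the elements $v_i:=v^{\ell^i}$ have the same type as $v$. By Steps~1 and~2, each $v_i$ has a cycle of length $\ell$. Choose a point $y_i$ on such a cycle. Then $v_jy_i=y_i$ if and only if $j>i$, contradicting stability.

\smallskip
Steps~3 and~4 together prove the proposition.
\end{proof}

For $m\geq0$ define
\[
\beta_n(m):=m+2p_{d+1},\qquad\text{where }d=mn+\tbinom n2
\]
and $p_i$ is the $i$th prime.

\begin{corollary}\label{beta}
Suppose $G$ is primitive of degree $k$, and $(T_j)$ holds for all $j\leq k-m$. Then $k<\beta_n(m)$.
\end{corollary}

\begin{proof}
We may assume $J:=k-m>0$. By Lemma~\ref{tail}, $\dim G_J\leq mn+\binom n2=d$. Proposition~\ref{cycles} gives $J/2<p_{d+1}$.
\end{proof}

\bigskip
\section{Bounding generic transitivity}

\noindent
Let $f(n)$ be the supremum of the degrees of all actions of dimension at most $n$, over all stable theories and all dimensions on them. Put $f(0)=0$. Since $\deg G=\deg G^\flat$, only strongly connected groups need be considered.

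\begin{theorem}\label{main}
There is an absolute constant $c_0$ such that $f(n)<(n+1)^{c_0n}$ for all $n\geq1$.
\end{theorem}

The proof is by induction on $n$. Fix $n\geq1$, assume that $F:=f(n-1)$ is finite, and set
\[
R:=(n-1)F+\tbinom{n-1}2,\qquad L:=F+n.
\]
By Lemma~\ref{tail}, a group with a primitive action of dimension less than $n$ has dimension at most $R$. Until the end of the proof, $G$ denotes a strongly connected group.

\subsection{Removing the small quotients}
Among the finite intersections of normal subgroups of $G$ of codimension at most $R$, choose one, $M$, of least dimension. Put $D(G):=M^\flat$. This is the largest strongly connected subgroup contained in all normal subgroups of codimension at most $R$. It is therefore defined over the same parameters as $G$, and is normalised by anything that normalises $G$. If $H\leq G$ is strongly connected then $D(H)\leq D(G)$. The iterates $D^i(G)$ are eventually constant, and we call their final value $D^\infty(G)$.

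\begin{lemma}\label{core}
If $H\leq G$ has codimension less than $n$, then $D^n(G)\leq H$. Consequently $D^\infty(H^\flat)=D^\infty(G)$.
\end{lemma}

\begin{proof}
Suppose $H\neq G$. Choose $M\geq H$ of least positive codimension. By Fact~\ref{stablefacts}(1) and Lemma~\ref{flat}(1), we can take $M$ relatively definable. Modulo its kernel, the action of $G$ on $G/M$ is primitive of dimension less than $n$. So the kernel has codimension at most $R$, and $D(G)\leq M$. The codimension of $H\cap D(G)$ in $D(G)$ is then at most $\dim M-\dim H<\codim H$. Iterating gives the first assertion. The second follows by applying $D^\infty$ to $D^n(G)\leq H^\flat\leq G$.
\end{proof}

Now suppose $(G,S)$ is an $n$-dimensional action of degree $k$.

\begin{lemma}\label{loss}
\ 
\begin{enumerate}
\item If $k>F$ then $G$ is primitive.
\item If $M$ is a strongly connected normal subgroup of degree $i<k-F$, then $\dim(M\cap G_i)=0$.
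\item $\deg D(G)\geq k-L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise some relatively definable $H\geq G_z$ has $0<\codim H<n$. The map $S\to G/H$ sends independent generics to independent generics. So the action on $G/H$, modulo its kernel, has degree at least $k$. This contradicts the definition of $F$.

(2) The group $(M\cap G_i)^\flat$ is normal in $G_i$ and has degree zero. As $G_i$ is primitive by~(1), this group is trivial by Lemma~\ref{normal}(1).

(3) Let $i=\deg D(G)$ and suppose $k-i>L$. Since $D(G_i)\leq D(G)\cap G_i$, part~(2) gives $D(G_i)=1$. By Lemma~\ref{normal}(2), $\dim G_i\leq R+n$. But $\dim G_i\geq(k-i)n>nL\geq R+n$.
\end{proof}

\subsection{The case of a small normal subgroup}
Put $B:=\beta_n(nL+1)$.

\begin{lemma}\label{affine}
If $G$ has a strongly connected normal subgroup $V$ of dimension $n$, then $k<B$.
\end{lemma}

\begin{proof}
We may assume $k>F$. Then $G$ is primitive and $V$ is transitive, with zero-dimensional point stabilisers. Name parameters for $V$. By Corollary~\ref{beta}, it suffices to prove $(T_j)$ when $j\geq1$ and $k-j>nL$.

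Let $\bar z=(z_1,\dots,z_j)$, and suppose that $(\bar z,y)$ is not free and $\dim(y/\bar z)>0$. Put $M=D^n(G_j)$. By Lemma~\ref{loss}(3), applied $n$ times, $M$ is nontrivial. The $G_j$-orbit of $y$ has dimension less than $n$, so $M$ fixes $y$ by Lemma~\ref{core}.

Write $y=vz_1$ with $v\in V$. As $M$ fixes both $z_1$ and $y$, the $M$-conjugacy class of $v$ lies in the zero-dimensional set $vV_{z_1}$. So $v$ belongs to the centraliser $C:=C_V(M)$. This subgroup is defined over $\bar z$ and normalised by $G_j$. Since $y\in Cz_1$ we have $\dim C>0$. Since $M$ fixes $Cz_1$ pointwise, Lemma~\ref{faithful} gives $\dim C<n$.

Let $z=z_{j+1}$, and consider the subgroup $H=\{g\in G_j:gz\in Cz\}$. It contains the stabiliser of $z$ in $G_j$, and $Hz=Cz\cap G_jz$. If $u\in C$ is generic over $\bar z,z$, then $uz$ is generic in $S$ over $\bar z$, and so lies in $G_jz$. Hence $\dim Hz=\dim C$, and $H$ has codimension strictly between $0$ and $n$ in $G_j$. But $G_j$ is primitive, because $k-j>F$.
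\end{proof}

\begin{corollary}\label{nontrivial}
If $k\geq B+L$ then $D^\infty(G)\neq1$.
\end{corollary}

\begin{proof}
Otherwise let $M$ be the last nontrivial term of the series $G,D(G),D^2(G),\dots$, and let $i=\deg M$. As $G$ is primitive, $i\geq1$. As $D(M)=1$, Lemma~\ref{loss}(3) applied to $M$ gives $i\leq L$. So $k-i\geq B>F$, and $\dim(M\cap G_i)=0$ by Lemma~\ref{loss}(2).

It follows that $(M\cap G_{i-1})^\flat$ is a normal subgroup of $G_{i-1}$ of dimension exactly $n$. Since $\deg G_{i-1}=k-i+1>B$, this contradicts Lemma~\ref{affine}.
\end{proof}

\subsection{The general case}

\begin{lemma}\label{outright}
Condition $(T_j)$ holds for all $j\leq k-(B+L)$.
\end{lemma}

\begin{proof}
We argue by induction on $j$, the case $j=0$ being trivial. Suppose $j\geq1$. Then $G_{j-1}$ is primitive, and $Z:=D^\infty(G_j)$ is nontrivial by Corollary~\ref{nontrivial}.

Let $H$ be the normaliser of $Z$ in $G_{j-1}$. It is defined over $\bar z=(z_1,\dots,z_j)$, and contains the stabiliser of $z_j$ in $G_{j-1}$. Since $Z$ fixes $z_j$, Lemma~\ref{normal}(1) shows that $H\neq G_{j-1}$. By primitivity $H$ has codimension $n$ in $G_{j-1}$, that is, $\dim Hz_j=0$.

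Suppose that $(\bar z,y)$ is not free and $\dim(y/\bar z)>0$. By $(T_{j-1})$, the tuple $(z_1,\dots,z_{j-1},y)$ is free. So $y=gz_j$ for some $g\in G_{j-1}$. The group $gG_jg^{-1}$ has codimension zero in the stabiliser of $y$ in $G_{j-1}$. As $\dim G_jy<n$, the intersection
\[
I=G_j\cap gG_jg^{-1}
\]
has codimension less than $n$ in $G_j$. It has the same codimension in $gG_jg^{-1}$. Two applications of Lemma~\ref{core} give
\[
Z=D^\infty(I^\flat)=gZg^{-1}.
\]
Thus $g\in H$ and $y\in Hz_j$. So $\dim(y/\bar z)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Either $k\leq F$, or $G$ is primitive and Lemma~\ref{outright} allows us to apply Corollary~\ref{beta} with $m=B+L$. Hence
\[
f(n)\leq\beta_n\bigl(\beta_n(nL+1)+L\bigr),\qquad\text{where }L=f(n-1)+n.
\]
In particular $f(n)$ is finite. By Chebyshev's estimate, $\beta_n(m)=O(mn\log(2mn))$ for $m\geq n$. Therefore
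\[
f(n)+n+1\leq c_1n^3L\log^2(2nL)
\]
for an absolute constant $c_1$. Suppose inductively that $L\leq n^{c_0(n-1)}$, as holds for $n=1$. Then the right-hand side is at most $c_2c_0^2n^7L$, with $c_2$ absolute. If $c_0$ is large enough, independently of $n$, this is at most $(n+1)^{c_0}L\leq(n+1)^{c_0n}$.
\end{proof}

We now fix the constant $c$ of the Introduction so that $nf(n)+n^2<N(n)$ for all $n\geq1$.

\begin{proof}[Proof of Theorem~\ref{A}]
Choose a proper relatively definable subgroup $H\geq G_z$ with $U(G/H)$ least. As $G$ is connected, $G/H$ is infinite. Write $U(G/H)=\omega^\alpha\cdot m+\varepsilon$ with $m\geq1$ and $\varepsilon<\omega^\alpha$. Use the dimension of Example~\ref{dims}(1), and replace $G$ by its quotient by the kernel of the action on $G/H$.

If $G^\flat H\neq G$, then $H$ lies in a proper relatively definable subgroup $H'$ with $U(G/H')<\omega^\alpha$. This contradicts minimality. So $G^\flat$ is transitive on $G/H$, and we have an $m$-dimensional action of degree at least $k$. Hence $k\leq f(m)$.

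Every forking extension of the generic type of $G/H$ has smaller dimension, so $\varepsilon=0$. The Lascar inequalities for the map $S\to G/H$ then show that the coefficient of $\omega^\alpha$ in $U(S)$ is at least $m$. Thus $m\leq n$.
\end{proof}

\begin{corollary}\label{prim}
In a stable theory with a dimension, suppose $(G,S)$ is a definably primitive permutation group with $0<\dim S=n<\infty$. Then $G^\flat$ is transitive, $\dim G\leq nf(n)+\binom n2$, and any $f(n)+n$ independent generic points form a base. In particular, Theorem~\ref{B} holds.
\end{corollary}

\begin{proof}
By Fact~\ref{stablefacts}(1), no subgroup lies strictly between $G_z$ and $G$. As $G^\flat$ is a nontrivial normal subgroup, $G^\flat G_z=G$. So we have a primitive $n$-dimensional action, of degree $k\leq f(n)$. Lemma~\ref{tail} bounds $\dim G$, and shows that the stabiliser of $z_1,\dots,z_{k+n-1}$ has dimension zero.

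Suppose $h$ lies in this stabiliser and also fixes $z_{k+n}$. Since $h$ has dimension zero over $z_1,\dots,z_{k+n-1}$, the point $z_{k+n}$ has dimension $n$ over $h$. So it is generic over $h$. Thus $h$ belongs to the zero-dimensional normal subgroup $K$ of Lemma~\ref{faithful}, and is centralised by the transitive group $G^\flat$. As $h$ has a fixed point, $h=1$.

For Theorem~\ref{B}, use Example~\ref{dims}(1) with $\alpha$ the leading exponent of $U(S)$. The transitivity of $G^\flat$ gives $U(S)=\omega^\alpha\cdot n$, as in the previous proof.
\end{proof}

\bigskip
\section{Bounding nonorthogonality}\label{nonorth}

\noindent
Let $p\in S(A)$ be stationary and let $X$ be type-definable over $A$. Recall that $p$ is {\em weakly orthogonal} to $X$ if its realisations are independent over $A$ from all tuples from $X$. It is {\em orthogonal} to $X$ if the same holds for all its nonforking extensions. An {\em image} of $p$ is the type over $A$ of an element of $\dcl(Aa)$, where $a\models p$. We use the following results from~\cite[\S7.1 and \S7.4]{GST}.

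\begin{fact}\label{binding}
\ 
\begin{enumerate}
\item If $p$ is nonorthogonal to $X$ then it has a nonalgebraic $X$-internal image.
\item Suppose $p$ is $X$-internal and weakly orthogonal to $X$. The automorphisms fixing $A\cup X$ pointwise induce a type-definable permutation group on the realisations of $p$, called the {\em binding group}. Its orbits on tuples are given by their types over $A\cup X$.
\item In a superstable theory, every nonalgebraic stationary type has a nonalgebraic image that is $r$-semiregular for some regular type $r$.
\end{enumerate}
\end{fact}

Given a dimension, call a stationary type {\em pure} if it has finite dimension and all its forking extensions have smaller dimension. By additivity, images and Morley powers of pure types are pure. An $r$-semiregular type is pure for the dimension of Example~\ref{dims}(2), and its dimension is its weight.

The passage from binding groups to generic transitivity in the next proof follows~\cite{H89,FM,FJM}.

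\begin{proposition}\label{purebound}
In a stable theory with a dimension, suppose $p\in S(A)$ is pure of dimension $n$ and nonorthogonal to $X$. Then $p^{(f(n)+1)}$ is not weakly orthogonal to $X$.
\end{proposition}

\begin{proof}
Suppose $p^{(k)}$ is weakly orthogonal to $X$, where $k\geq1$. Let $p'$ be a nonalgebraic $X$-internal image of $p$. It is pure of some dimension $m$ with $1\leq m\leq n$, and $(p')^{(k)}$ is weakly orthogonal to $X$. Being stationary, $(p')^{(k)}$ has a unique extension to $A\cup X$. So the binding group $G$ of $p'$ is transitive on its realisations.

Let $S$ be the set of realisations of $p'$, and name the parameters needed for the dimension and for a base of $G$. For $z\in S$, the orbit $G^\flat z$ has dimension $m$. By purity it contains a realisation of the nonforking extension of $p'$ to the parameters and $z$. By stationarity it contains all of them. Any two $G^\flat$-orbits therefore meet, so $G^\flat$ is transitive. Thus $(G,S)$ is an $m$-dimensional action of degree at least $k$, and $k\leq f(n)$.
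\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
By Fact~\ref{binding}(1) and~(3), $p$ has a nonalgebraic image $p'$ that is both $X$-internal and $r$-semiregular for some regular $r$. The weight of $p'$ is at most $n$. By Proposition~\ref{purebound}, $(p')^{(f(n)+1)}$ is not weakly orthogonal to $X$. Hence neither is $p^{(N(n))}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Use $q$-weight as the dimension, and let $X$ be the set of realisations of $q$. By Proposition~\ref{purebound}, some $\bar a\models p^{(N(n))}$ forks over $A$ with a tuple $\bar b$ from $X$. By purity, $\dim(\bar a/A\bar b)<\dim(\bar a/A)$.

Let $\bar b'$ be a maximal independent subtuple of $\bar b$. As $q$ is regular, $\dim(\bar b/A\bar b')=0$. Hence $\dim(\bar a/A\bar b')=\dim(\bar a/A\bar b)$. So $\bar a$ forks with $\bar b'$, which realises a Morley power of $q$.
\end{proof}

\bigskip
\section{Limits of the results}\label{limits}

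\noindent
We first show that Theorem~\ref{D} fails if $p$ is only assumed to have finite weight and to be nonorthogonal to $q$.

\begin{example}
Let $K\supsetneq C$ be a pair of algebraically closed fields, and let $q$ be the generic type of $K$. It is regular and orthogonal to $C$. Fix $k\geq 1$, and add a new sort $Z$ that is a torsor for the additive group of polynomials over $K$ of degree less than $k$. For $t\in C$, let $Z_t$ be the quotient of $Z$ by the polynomials vanishing at $t$.

Let $p$ be the type of $(t,z)$, where $t$ is generic in $C$ and $z\in Z_t$. Once a point of $Z$ is named, $p$ becomes the generic type of $C\times K$. So $p$ has weight two and is nonorthogonal to $q$. For distinct $t_1,\dots,t_k$, interpolation shows that the translations of $Z$ are transitive on $Z_{t_1}\times\dots\times Z_{t_k}$. These translations are automorphisms fixing $K$. Hence $p^{(k)}$ is weakly orthogonal to $q^{(\omega)}$.
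\end{example}

For finite rank types in $\dcf_0$, both Morley powers can be bounded~\cite[Theorem~D]{FJM}. This is impossible in general, even for regular types. The example is a direct application of Hrushovski's amalgamation construction~\cite{H93}, and we claim no originality for the method.

\begin{proposition}
For every $k\geq1$ there is an $\omega$-stable theory with nonorthogonal regular types $p,q\in S(\emptyset)$ such that $p^{(k)}$ is weakly orthogonal to $q^{(k)}$.
\end{proposition}

\begin{proof}
Consider finite two-sorted hypergraphs in which each edge has $k+1$ vertices of each sort. Let $\delta(Y)$ be the number of vertices of $Y$ minus the number of edges. Call $A\subseteq B$ self-sufficient if $\delta(Y)\geq\delta(A)$ whenever $A\subseteq Y\subseteq B$. Let $\mathcal K$ be the class of hypergraphs all of whose subsets $Y$ satisfy $\delta(Y)\geq\min(|Y|,2k)$.

Suppose $B,C\in\mathcal K$ and $A=B\cap C$ is self-sufficient in $B$. Let $Y$ be a subset of their free amalgam. If $|Y\cap C|\geq2k$, then $\delta(Y)\geq\delta(Y\cap C)\geq2k$. Otherwise $Y\cap C$ has no edges, and $\delta(Y)=\delta(Y\cap B)+|Y\setminus B|\geq\min(|Y|,2k)$. So $\mathcal K$ has the full amalgamation property.

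By the general theory~\cite{H93,BS}, the generic structure of $\mathcal K$ is saturated and $\omega$-stable. The type of a finite self-sufficient set is determined by its isomorphism type, each sort has a regular generic type, and a self-sufficient set without edges is an independent set of generics. Let $p$ and $q$ be the two generic types. Every set of $2k$ vertices is self-sufficient and has no edges, so $p^{(k)}$ and $q^{(k)}$ are weakly orthogonal. A self-sufficient copy of a single edge gives dependent realisations of $p^{(k+1)}$ and $q^{(k+1)}$.
\end{proof}

Finally, the action of $\mathrm{PGL}_{n+1}$ on $\mathbb P^n$ shows that $f(n)\geq n+2$. Now that $f$ is known to be finite, the conjecture of Borovik and Cherlin suggests the following.

\begin{question}
Is $f(n)=n+2$ for all $n\geq1$?
\end{question}

\bigskip
\end{document}
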